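\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\T}{\mathcal T}
\newcommand{\V}{\mathcal V}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\sv}{\mathsf v}
\newcommand{\sw}{\mathsf w}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\eps}{\varepsilon}

\title{\bf Charge Transport in Continuum\\ Quantum Hall Systems without Averaging}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent
We study interacting electrons on a two-dimensional torus of linear size $L$, described by a magnetic Schr\"odinger operator with smooth disorder and a smooth repulsive pair potential. The model has no lattice, no ultraviolet cutoff and no projection onto Landau levels. We assume that, for a single value of the gauge parameters, a spectral gap separates the lowest $q$ eigenvalues from the rest of the spectrum. We prove that the Hall conductance at that value is a multiple of $e^2/(hq)$, and that the acceleration coefficients (Drude weights) vanish, up to finite size corrections. For short-range interactions the corrections are smaller than every inverse power of $L$. For interactions with an unscreened Coulomb tail they are bounded by an explicit inverse power of $L$. The interaction need not be weak, and no topological order is assumed. For smooth potentials, this removes the average over the gauge parameters from Koma's theorem and extends the theorem of Hastings and Michalakis from the lattice to the continuum.

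\bigskip\hrule\bigskip
\noindent{\bf KEY WORDS:} Quantum Hall effect; continuum fermions; Coulomb interaction; finite size corrections; Lieb--Robinson bounds.

\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

The geometric explanation of the quantum Hall effect began with non-interacting electrons in a periodic potential \cite{TKNN}. It was carried over to many-body Schr\"odinger operators in refs.~\cite{NTW,AS}, at a price. The quantity shown to be a Chern number is the average of the Hall conductance over two gauge parameters, the fluxes through the handles of a torus, and a gap has to be assumed for all their values. Physical arguments that the average is unnecessary were given in ref.~\cite{NT}.

Koma \cite{Koma} treated the continuum model with disorder and interactions rigorously. He showed that the linear response to a constant electric field consists of the Hall conductance $\sigma_{xy}$ and of terms $\gamma_{sy}\,t$, $s=x,y$, which grow with the time $t$. When a gap lies above $q$ ground states for all gauge parameters, he obtained
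\begin{equation}
\overline{\sigma_{xy}}=-\frac{e^2}{h}\frac pq,\qquad \overline{\gamma_{sy}}=0
\label{averaged}
\end{equation}
for the averages, with an integer $p$. For non-interacting electrons he removed the average, with an error $O(L^{-1})$. The corresponding estimate for interacting electrons is the first of the two issues raised in Section~7 of his paper, and it was left open there.

On a lattice the problem has since been solved. Hastings and Michalakis \cite{HM} proved quantization without averaging, for short-range interactions and a gap at one value of the fluxes. Shorter proofs and fractional versions are in refs.~\cite{BBDF1,BBDF2,BBDF3,Koma2}, and the insensitivity of response coefficients to the fluxes is discussed in ref.~\cite{Watanabe}. See also ref.~\cite{GMP} for weak interactions and refs.~\cite{KS,Drouot} for infinite lattices.

The proofs which start from a gap rest on Lieb--Robinson bounds \cite{LR}, and hence on bounded local interactions. In the continuum, neither the velocity of an electron nor the local number of electrons is bounded. Lieb--Robinson bounds are known there for regularized interactions \cite{GNRS,HLS,BdN}. Very recently Lemm, Lu and Singh \cite{LLS} obtained one for a smooth, non-negative, finite-range pair potential in one dimension, and they explain why their estimates do not close in higher dimensions. For the Hall effect in the continuum, there are recent results on the Hartree--Fock approximation \cite{CGMT} and on Laughlin's wavefunctions \cite{BSSW}. We know of no earlier proof of quantization without averaging for the interacting Schr\"odinger operator itself. Nor do we know of one which allows a Coulomb tail, even on a lattice.

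In this paper we prove
\begin{equation}
\sigma_{xy}=-\frac{e^2}{h}\frac pq+O(L^{-k}),\qquad \gamma_{sy}=O(L^{-k})
\label{informal}
\end{equation}
for Koma's model with smooth potentials, assuming the gap only at the gauge parameters in question. Every $k$ is allowed if the interaction decays rapidly. If it decays only like $1/|r|$, we can take $k=1/(64q^2)$.

The proof has three parts. First, adding a static charge anywhere in the system cannot cost much less than adding an electron. From this we deduce that in low-energy states all velocities and local densities are at most $L^\eps$. The dynamics of these states can then be replaced by a bounded one, which obeys a Lieb--Robinson bound. Second, we thread fluxes through the torus in the manner of refs.~\cite{HM,BBDF1,BBDF2}, in a form which needs neither a gap for the bounded Hamiltonian nor topological order. Third, we remove the Coulomb tail. We replace it by its mean field and add a finite-range penalty on density fluctuations. The penalty is large enough to preserve the gap by the variational principle, and small enough to leave the ground states almost unchanged.

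The paper is arranged in the following way. Section~\ref{sec:model} contains the model and the theorems, and Section~\ref{sec:prelim} some conventions. Low-energy states are estimated in Section~\ref{sec:low}, and their locality is established in Section~\ref{sec:local}. The short-range case is completed in Section~\ref{sec:flux}, and the long-range case in Section~\ref{sec:long}. Two auxiliary facts are proved in Appendices~\ref{app:coulomb} and \ref{app:centers}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\Section{The model and the main results}\label{sec:model}

Let $\T$ be the torus with sides $L_x,L_y$, and put $L=\min\{L_x,L_y\}$. We write $|r|$ for the distance from $r$ to $0$ in $\T$, and $\langle r\rangle=(1+|r|^2)^{1/2}$. The Hamiltonian of $N$ spinless electrons is
\begin{equation}
H(\phi)=\sum_{j=1}^N\left\{\frac1{2m_e}\bigl[p_j+eA(r_j)+\phi\bigr]^2+W(r_j)\right\}+\sum_{i<j}V(r_i-r_j),
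\label{ham}
\end{equation}
with gauge parameters $\phi=(\phi_x,\phi_y)$. Here $A=(-By,0)+A_{\rm P}$ with $B>0$, the potentials $A_{\rm P},W,V$ are periodic, and $V$ is even. As in ref.~\cite{Koma}, where $V$ is called $W^{(2)}$, the torus carries an integer number $M$ of flux quanta and the wavefunctions obey magnetic periodic boundary conditions. The filling factor is $\nu=N/M$. We assume $L_x,L_y\le CL$ and $N\le CL^2$.

Throughout, $c$, $C$, $C_k$, etc.\ are positive constants. They may depend on $B$, on $q$ and on the constants in our assumptions. They do not depend on $L_x,L_y,N,\phi$, or otherwise on the potentials.

\begin{assumption}\label{as:pot}
The potentials are smooth. The functions $W$ and $\operatorname{curl}A_{\rm P}$, and each of their derivatives, are bounded uniformly in $L$. For every multi-index $\alpha$,
\begin{equation}
|\partial^\alpha V(r)|\le C_\alpha\langle r\rangle^{-1-|\alpha|}.
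\label{decay}
\end{equation}
The interaction is repulsive in the following sense. There is an even probability density $\varpi$ on $\T$, with $\varpi(r)\le C\varpi(r')$ for $|r-r'|\le1$, such that
\begin{equation}
V-V*\varpi\ge c\,\varpi-C/|\T|.
\label{repulsive}
\end{equation}
\end{assumption}

Every $V\ge0$ with $\int V\le C$ satisfies (\ref{repulsive}), with $\varpi=1/|\T|$. The assumption also covers the potential $(|r|^2+d^2)^{-1/2}$, $d>0$, periodized with a neutralizing background and with any positive coupling constant; see Appendix~\ref{app:coulomb}. This is the usual model of the Coulomb interaction in a layer of finite thickness.

Let $E_1\le E_2\le\cdots$ be the eigenvalues of $H(\phi)$, repeated according to multiplicity, and fix an integer $q\ge1$.

\begin{assumption}\label{as:gap}
For the given value of $\phi$,
\[
E_q-E_1\le C,\qquad E_{q+1}-E_q\ge\Delta,
\]
where $\Delta>0$ is independent of $L$.
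\end{assumption}

This is weaker than Assumption~2.1 of ref.~\cite{Koma}. It concerns one value of $\phi$, and the splitting $E_q-E_1$ need not tend to zero.

Let $P(\phi)$ be the spectral projection for the lowest $q$ eigenvalues. The linear response coefficients of the state $P/q$ are derived in Sections~3 and 5.1 of ref.~\cite{Koma}. We take the resulting formulas as definitions:
\begin{equation}
\sigma_{xy}=-\frac{i\hbar e^2}{qL_xL_y}\Tr P\left[\frac{\partial P}{\partial\phi_x},\frac{\partial P}{\partial\phi_y}\right],\qquad
\gamma_{sy}=\frac{e^2}{qL_xL_y}\frac{\partial^2}{\partial\phi_s\partial\phi_y}\Tr HP.
\label{coeff}
\end{equation}

\begin{theorem}\label{thm:long}
Under Assumptions~\ref{as:pot} and \ref{as:gap}, for all sufficiently large $L$ there is an integer $p$ such that
\begin{equation}
\left|\sigma_{xy}(\phi)+\frac{e^2}{h}\frac pq\right|\le CL^{-1/(64q^2)},\qquad
|\gamma_{sy}(\phi)|\le CL^{-1/(64q^2)}\quad(s=x,y).
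\label{main}
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:short}
Suppose in addition that $|V(r)|\le C_k\langle r\rangle^{-k}$ for every $k$. Then both bounds in (\ref{main}) hold with $C_kL^{-k}$ on the right-hand side, for every $k$.
\end{theorem}

The proofs are completed in Sections~\ref{sec:longproof} and \ref{sec:shortproof}, respectively. The integer $p$ can be identified in two situations.

\begin{coro}\label{coro}
Let Assumption~\ref{as:pot} hold, and let $L$ be sufficiently large.
\begin{enumerate}
\item[(i)] If Assumption~\ref{as:gap} holds for every $\phi$, then $p$ is independent of $\phi$ and is the integer in (\ref{averaged}).
\item[(ii)] Let $A_{\rm P}=0$. If Assumption~\ref{as:gap} holds at one $\phi$ for all the potentials $\tau W$, $0\le\tau\le1$, then $p/q=\nu$ exactly.
\end{enumerate}
\end{coro}

Let us also say what is not proved. The gap is an assumption, as it is in refs.~\cite{Koma,HM}. The averaged statement (\ref{averaged}) holds for bounded measurable $W$ and $V$, whereas we need smoothness. In particular, the singularity of $1/|r|$ at the origin is not covered. We do not expect the exponent in Theorem~\ref{thm:long} to be optimal.

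%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\Section{Small changes of the gauge parameters}\label{sec:prelim}

From now on $\hbar=2m_e=e=1$, $L$ is large, and $\phi$ is fixed and dropped from the notation. Put $v=-i\nabla+A+\phi$. We write $h=v^2$ for the kinetic energy of one electron, and $\mathfrak F_N$ for the antisymmetric $N$-electron space.

A quantity is \emph{polynomially bounded} if its norm is at most $CL^C$. It is \emph{negligible} if its norm is at most $C_kL^{-k}$ for every $k$. We write $X\approx Y$ if $X-Y$ is negligible. These bounds are uniform in all auxiliary parameters. We use the interpolation inequality
\begin{equation}
\|f^{(j)}\|_\infty\le C\bigl(\delta^{-j}\|f\|_\infty+\delta^{n-j}\|f^{(n)}\|_\infty\bigr),\qquad 0<j<n,\quad 0<\delta\le1,
\label{interp}
\end{equation}
for functions on a fixed disc. It shows that a relation $\approx$ may be differentiated when the higher derivatives of both sides are polynomially bounded.

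An operator on $\mathfrak F_N$ is \emph{supported in} $Z\subset\T$ if it is the restriction of a number-conserving operator on Fock space which acts only on the factor belonging to $L^2(Z)$. Operators with disjoint supports commute.

For a smooth real one-form $a$, let $H[a]$ be obtained from $H$ by the substitution $v\to v+a$. We write $\partial_b$ for the derivative with respect to $a$ in the direction $b$, and $J(b)=\partial_bH$. All the one-forms below have derivatives of each order bounded uniformly in $L$. With $\rho(f)=\sum_jf(r_j)$ and $g_f=e^{-i\rho(f)}$, gauge covariance reads
\begin{equation}
H[a+df]=g_fH[a]g_f^*.
\label{gauge}
\end{equation}

Let $H_\theta=H[\theta_1\,dx/L_x+\theta_2\,dy/L_y]$, and let $P_\theta$ be the projection for its lowest $q$ eigenvalues. Put
\begin{equation}
\Omega=i\Tr P_\theta[\partial_1P_\theta,\partial_2P_\theta]\Big|_{\theta=0},\qquad \E(\theta)=\Tr H_\theta P_\theta .
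\end{equation}
By (\ref{coeff}), $\sigma_{xy}$ equals $-2\pi\Omega/q$ in units of the conductance quantum, and $\gamma_{sy}$ is a bounded multiple of a second derivative of $\E$. We therefore have to estimate
\begin{equation}
\operatorname{err}(H):=\operatorname{dist}(2\pi\Omega,\mathbb Z)+\max_{i,j}|\partial_i\partial_j\E(0)|.
\end{equation}

\begin{lemma}\label{lem:twist}
Let $H=\sum_jh_j+\V$, with any bounded real function $\V$, satisfy Assumption~\ref{as:gap}. There is $\theta_0>0$, independent of $L$, such that for $|\theta|\le\theta_0$ the operator $H_\theta$ satisfies Assumption~\ref{as:gap} with the gap $\Delta/2$. On this disc each derivative of $P_\theta$ and of $\E(\theta)$ is bounded uniformly in $L$. A negligible change of $\V$ changes $\operatorname{err}(H)$ by a negligible amount.
\end{lemma}

\begin{proof}
We have $H_\theta=H+\theta_1I_1+\theta_2I_2+N(\theta_1^2/L_x^2+\theta_2^2/L_y^2)$ with symmetric operators $I_1,I_2$. For $\theta=(\pm2\pi,0)$ and $(0,\pm2\pi)$, the operator $H_\theta$ is gauge equivalent to $H$; this is the twist of Lieb, Schultz and Mattis \cite{LSM}. Hence $\pm2\pi I_j\le H-E_1+C$. The perturbation is thus form bounded with constants independent of $L$. Expand the resolvent in a Neumann series on a contour of bounded length around $[E_1,E_q]$. The series converges uniformly for small complex $\theta$, and all the statements follow \cite[Chap.~VII, \S4]{Kato}.
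\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\Section{Velocities and densities in low-energy states}\label{sec:low}

The gap is not used in this section.

\subsection{The cost of one fast electron}

We let $H$ act also on the larger space $L^2(\T)\otimes\mathfrak F_{N-1}$, in which the first electron is distinguished. The number $E_1$ remains the fermionic ground state energy.

\begin{lemma}\label{lem:insert}
Under Assumption~\ref{as:pot}, for all gauge parameters,
\begin{equation}
H-E_1\ge h_1-C\qquad\text{on }L^2(\T)\otimes\mathfrak F_{N-1}.
\label{coercive}
\end{equation}
\end{lemma}

The averaging over the position of a charge in the following proof is related to the isotropic averaging used for classical Coulomb gases \cite{Thoma}.

\begin{proof}
Let $H'$ be the Hamiltonian of the electrons $2,\dots,N$, and let $U(r)=\sum_{j\ge2}V(r-r_j)$. Let $r_0$ minimize the ground state energy of $H'+U(r)$ on $\mathfrak F_{N-1}$. Call the minimum $E'$, and let $\Phi$ be a normalized ground state at $r_0$, with one-particle density $n$. Since $H\ge h_1+W(r_1)+E'$, it suffices to prove $E_1\le E'+C$.

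By the choice of $r_0$, the function
\[
w(r)=\langle\Phi,(H'+U(r)-E')\Phi\rangle=\langle\Phi,(U(r)-U(r_0))\Phi\rangle
\]
is non-negative. By (\ref{repulsive}),
\[
\int\varpi(r-r_0)w(r)\,dr=-\int(V-V*\varpi)(r-r_0)\,n(r)\,dr\le C-c\int\varpi(r-r_0)n(r)\,dr .
\]
Thus $\int\varpi(r-r_0)(w+n)(r)\,dr\le C$. Because $\varpi$ varies slowly, for each $\delta\le1/2$ there is a disc $D_{2\delta}$ of radius $2\delta$ with $\int_{D_{2\delta}}(w+n)\le C\delta^2$. Fix $\delta$ so that this bound is at most $1/2$, and let $D_\delta$ be the concentric disc of radius $\delta$.

Choose a normalized one-particle function $f$ supported in $D_\delta$, with $\|f\|_\infty\le C$ and $\langle f,(h+W)f\rangle\le C$. This is possible because the magnetic field is bounded. Choose a Lipschitz function $\beta\ge0$ which is $\pi/2$ on $D_\delta$ and vanishes outside $D_{2\delta}$. Put $\Theta=\min\{\pi/2,\sum_{j\ge2}\beta(r_j)\}$ and $\Phi'=(\cos\Theta)\Phi$. Then $\|\Phi'\|^2\ge1/2$, and $\Phi'$ has no electron in $D_\delta$.

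The operator $O=H'+\int|f(r)|^2U(r)\,dr-E'$ is non-negative. The IMS localization formula \cite{CFKS} for the pair $\cos\Theta,\sin\Theta$ therefore gives
\[
\langle\Phi',O\Phi'\rangle\le\langle\Phi,O\Phi\rangle+\langle\Phi,|\nabla\Theta|^2\Phi\rangle\le\int|f|^2w+C\int_{D_{2\delta}}n\le C .
\]
The antisymmetrized product of $f$ and $\Phi'$ has no exchange energy, since the supports are disjoint. Its energy per unit norm is $E'+\langle f,(h+W)f\rangle+\langle\Phi',O\Phi'\rangle/\|\Phi'\|^2\le E'+C$.
\end{proof}

\subsection{A class of Hamiltonians}

For the Coulomb case we need a slightly larger class than (\ref{ham}). Fix the lengths
\[
\ell=L^{7/8},\qquad R=L^{9/10},\qquad L_0=L/100,
\]
and a smooth function $u\ge0$ supported in the unit disc, with $\int u=1$. For a signed measure $\mu$ on $\T$, put
\begin{equation}
Y_z(\mu)=\int u\Bigl(\frac{r-z}{\ell}\Bigr)d\mu(r),\qquad \|\mu\|_*^2=\frac L{\ell^4}\int_\T Y_z(\mu)^2\,dz .
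\end{equation}
We regard the empirical measure $\varrho=\sum_j\delta_{r_j}$ as a function of the configuration with values in the real Hilbert space defined by this norm. By scaling,
\begin{equation}
\|\partial^\alpha\delta_r\|_*^2\le C_\alpha L\ell^{-2-2|\alpha|},\qquad
\sum_j\|\nabla_j\varrho\|_*^2\le\eta^2,\quad\text{where }\eta:=CL^{-1/4}.
\label{eta}
\end{equation}
We call
\begin{equation}
H=\sum_jh_j+\V,\qquad \V=\sum_jW(r_j)+\sum_{i<j}V(r_i-r_j)+\lambda\|\varrho-m\|_*^2+\text{const}
\label{tame}
\end{equation}
\emph{tame} if the following two conditions hold.
\begin{enumerate}
\item[(T1)] The magnetic field is as in Assumption~\ref{as:pot}, and $V$ satisfies (\ref{decay}). The potential $W$ and the constant are polynomially bounded, and $|\partial^\alpha W|\le C_{\alpha,\eps}L^\eps$ for all $\alpha\ne0$ and $\eps>0$. The measure $m$ is positive with mass $N$. Either $\lambda=0$ or $1\le\lambda\le\eta^{-2}$.
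\item[(T2)] With $F=(1+\lambda\|\varrho-m\|_*^2)^{1/2}$, one has $H-E_1\ge h_1+cF^2-C$ on $L^2(\T)\otimes\mathfrak F_{N-1}$.
\end{enumerate}
Note that $|\nabla F|\le1$. By Lemma~\ref{lem:insert}, the Hamiltonian (\ref{ham}) is tame with $\lambda=0$.

\subsection{Regularity of the low-energy states}

The letter $\sv$ denotes a monomial in the two velocity components of the first electron. For $\kappa>0$, we call an $L$-dependent smooth vector $\psi\in\mathfrak F_N$ \emph{$\kappa$-regular} if
\begin{equation}
\|\sv\psi\|+\|F^k\psi\|\le C_kL^{C+\kappa k}\qquad\text{for all $k$ and all $\sv$ of degree $k$},
\end{equation}
with $C$ independent of $k$.

The operators $H$ and $J(b)$ preserve $\kappa$-regularity, with a larger $C$. This follows from the Leibniz rule and the Schwarz inequality. Indeed, the derivatives of $\V$ are bounded by $C_\alpha L^C$, and $\|\sv h_j\psi\|^2\le\|\sv^*\sv\psi\|\,\|h_j^2\psi\|$ for $j\ne1$. In $\|F^kh_j\psi\|^2=\langle h_jF^{2k}h_j\psi,\psi\rangle$, the first two derivatives of $F^{2k}$ are at most $C_kF^{2k}$.

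Tile $\T$ by congruent rectangular \emph{cells} $z$ with sides between $1$ and $2$, and let $n_z$ be the number of electrons in $z$. We use the same letter for a cell and its center.

\begin{lemma}\label{lem:pauli}
Let $\sigma>0$, and suppose that $\psi\in\mathfrak F_N$ satisfies $\|\sv\psi\|\le C_kL^{C+\sigma k}$ for all $k$ and all $\sv$ of degree $k$. Then $1(\max_zn_z>L^{2\sigma+\eps})\psi\approx0$ for every $\eps>0$.
\end{lemma}

\begin{proof}
Let $K=L^{2\sigma+\eps/2}$, let $\pi=1(h\le K)$, and put $\psi'=\pi^{\otimes N}\psi$. Since $1-\pi^{\otimes N}\le\sum_j(h_j/K)^k$ for every $k$, we have $\psi'\approx\psi$. The diamagnetic inequality \cite{CFKS} gives $\Tr 1_z\pi\le 3\Tr1_ze^{-h/K}\le CK$. By antisymmetry,
\[
\langle\psi',e^{n_z}\psi'\rangle\le\det(1+2\pi1_z\pi)\,\|\psi'\|^2\le e^{CK}\|\psi'\|^2 .
\]
Markov's inequality and a sum over the cells finish the proof.
\end{proof}

\begin{pro}\label{pro:regular}
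Let $H$ be tame and $\kappa>0$. The unit vectors in the range of $1(H-E_1\le L^{2\kappa})$ are $\kappa$-regular, uniformly.
\end{pro}

\begin{proof}
These vectors $\psi$ are smooth. For an operator $O$, let $[\![O]\!]$ be the supremum of $\|O\psi\|$ over them. Then $\|O(H-E_1)\psi\|\le L^{2\kappa}[\![O]\!]$. From the identity
\[
\operatorname{Re}\langle F^k\psi,F^k(H-E_1)\psi\rangle=\langle F^k\psi,(H-E_1)F^k\psi\rangle-\bigl\||\nabla F^k|\psi\bigr\|^2
\]
and (T2), we get $c[\![F^{k+1}]\!]^2\le(L^{2\kappa}+C)[\![F^k]\!]^2+k^2[\![F^{k-1}]\!]^2$. Hence $[\![F^k]\!]\le C_kL^{\kappa k}$.

Let $S_k\ge1$ be the maximum of $[\![\sv]\!]$ over all $\sv$ of degree at most $k$. For $\sv$ of degree $k$, apply (T2) to $\sv\psi$ and write $(H-E_1)\sv=\sv(H-E_1)+[h_1,\sv]+[\V,\sv]$. The commutator $[h_1,\sv]$ has degree at most $k$, with bounded coefficients. We obtain
\begin{equation}
S_{k+1}^2\le C_k\bigl(L^{2\kappa}S_k^2+S_kX_k\bigr),\qquad
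X_k=\max_{1\le|\alpha|\le k,\ \deg\sv'<k}[\![(\partial_{r_1}^\alpha\V)\,\sv']\!],
\end{equation}
with $X_0=0$. By induction on $k$,
\begin{equation}
X_k\le C_kL^{\mu}S_{k-1}\ \ \text{for all }k\ge1\quad\Longrightarrow\quad
S_k\le C_kL^{\sigma k},\quad \sigma=\max\{\kappa,\mu/3\}.
\label{boot}
\end{equation}
The premise holds for some $\mu$, because the derivatives of $\V$ are bounded by $C_\alpha L^C$.

Suppose now that $S_k\le C_kL^{\sigma k}$ with $\sigma\ge\kappa$. Let $n_z'$ and $F'$ be computed from the electrons $2,\dots,N$ alone. Then $n_z'\le n_z$, and $F'\le F+C$ by (\ref{eta}). For $\alpha\ne0$, (T1) and (\ref{eta}) give
\begin{equation}
|\partial^\alpha_{r_1}\V|\le C_\alpha\bigl(L^\kappa+\log L\cdot\max_zn_z'+F'\bigr).
\end{equation}
Let $\mathcal B$ be the set on which $\max_zn_z'>L^{2\sigma+\kappa/4}$ or $F'>L^{2\kappa}$. Outside $\mathcal B$ the last bound is $O(L^{2\sigma+\kappa/2})$. By Lemma~\ref{lem:pauli} and the bound on $F^k$, we have $1_{\mathcal B}\psi\approx0$. Since $\mathcal B$ does not involve $r_1$,
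\[
\|1_{\mathcal B}\sv'\psi\|^2=\langle\sv'^*\sv'\psi,1_{\mathcal B}\psi\rangle\approx0 .
\]
So the premise of (\ref{boot}) holds with $\mu=2\sigma+\kappa/2$, and $\sigma$ can be replaced by $\max\{\kappa,(2\sigma+\kappa/2)/3\}$. Finitely many such steps lead to $\sigma=\kappa$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\Section{Locality of the response}\label{sec:local}

In this section $H$ is tame, $V(r)=0$ for $|r|\ge R$, and $0<\kappa\le1/200$.

\subsection{A bounded Hamiltonian}

We cut off the velocities and the occupation numbers, as is done in the work on lattice bosons \cite{KuS,YL} and in ref.~\cite{LLS}. Our cutoff is exactly gauge covariant.

A \emph{block} is the $3\times3$ array $X_z$ of cells centered at $z$. Let $\bar n=L^{3\kappa}$. For a union $X$ of cells, let $\Pi_X$ be the projection on the configurations with $n_z\le\bar n$ for all cells in $X$, and put $\Pi=\Pi_\T$. Let $\chi$ be even, smooth, compactly supported, and equal to $1$ on $[-1,1]$. Define $\tau$ by $\xi^2\chi(\xi/L^{2\kappa})=\int\tau(y)e^{iy\xi}dy$. Then $\|\tau\|_1\le CL^{4\kappa}$, and $\int_{|y|>1}|\tau|\approx0$. Put
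\begin{equation}
\tilde h[a]=\sum_{s=x,y}\int_{-1}^1\tau(y)\,e^{iy(v_s+a_s)}dy,\qquad
T_z[a]=\Pi_{X_z}\,d\Gamma\Bigl(\frac{1_z\tilde h[a]+\tilde h[a]1_z}2\Bigr)\Pi_{X_z},
\end{equation}
where $d\Gamma$ denotes second quantization. The operator $e^{iy(v_s+a_s)}$ is parallel transport over the distance $|y|$. Hence $T_z[a]$ is supported in $X_z$, depends on $a$ only there, and has norm at most $CL^{7\kappa}$.

With $y_z=Y_z(\varrho-m)/\ell$ for $z\in\T$, the penalty in (\ref{tame}) equals $\lambda L\ell^{-2}\int y_z^2\,dz$, and $\lambda L\ell^{-2}\le C$. Let $\V^\kappa$ be obtained from $\V$ by replacing $y_z^2$ with $y_z^2\chi(y_z)$. Define
\begin{equation}
H^\kappa[a]=\sum_zT_z[a]+\V^\kappa,\qquad H^\kappa=H^\kappa[0].
\end{equation}
We split $\V^\kappa$ into terms belonging to single cells, to pairs of cells, and to the points $z$ in the penalty. All terms of $H^\kappa[a]$ then have supports of diameter at most $2R$, commute with $\Pi$, and obey (\ref{gauge}). The sum of their norms is polynomially bounded. We make no claim about the spectrum of $H^\kappa$.

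\begin{lemma}\label{lem:agree}
If $\psi$ is $\kappa$-regular, then $\Pi\psi\approx\psi$, $H^\kappa\psi\approx H\psi$ and $(\partial_bH^\kappa)\psi\approx J(b)\psi$.
\end{lemma}

\begin{proof}
The first relation is Lemma~\ref{lem:pauli}. The moment bounds for the velocity give $d\Gamma(\tilde h)\psi\approx\sum_jh_j\psi$, and the right-hand side is again regular. Therefore $\sum_zT_z\psi\approx\Pi\,d\Gamma(\tilde h)\Pi\psi\approx\sum_jh_j\psi$.

Next, $1(F>L^{2\kappa})\psi\approx0$. Let $\lambda\ge1$ and $F\le L^{2\kappa}$. On the unit disc, the function $\zeta\mapsto y_{z+\ell\zeta}$ has $L^2$ norm at most $L^{-1/2+2\kappa}$, and its derivatives are $O(N/\ell)=O(L^{9/8})$. The Gagliardo--Nirenberg inequality with ten derivatives gives $|y_z|\le C(L^{-1/2+2\kappa})^{9/10}(L^{9/8})^{1/10}\le1$. So $\V^\kappa=\V$ on these configurations, and $H^\kappa\psi\approx H\psi$.

The same argument gives $H^\kappa[tb]\psi\approx H[tb]\psi$ for $|t|\le1$. Differentiate this relation by (\ref{interp}).
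\end{proof}

\subsection{Commutator bounds}

In this subsection all operators are restricted to the range of $\Pi$. We introduce two kinds of \emph{elementary operators}, each \emph{located} at a point $z$:
\begin{enumerate}
\item[(a)] operators of norm at most one which are supported in the block $X_z$ and commute with every $\Pi_{z'}$;
\item[(b)] the unitaries $e^{i\xi y_z}$ with $|\xi|\le1$.
\end{enumerate}
Operators of kind (a) conserve the number of electrons in their block. A \emph{word} $\sw$ is a product of $|\sw|$ elementary operators.

\begin{lemma}\label{lem:words}
For each elementary operator $G$, the commutator $[H^\kappa,G]$ is a sum or integral $\sum c_\sw\sw$ of words whose factors are located within the distance $2R$ of the location of $G$. Moreover $\sum|c_\sw|\,|\sw|^k\le C_kL^{10\kappa}$ for every $k$.
\end{lemma}

\begin{proof}
Let $G$ be of kind (a), with block $X$ centered at $z_0$. Only boundedly many $T_z$ fail to commute with $G$, and $T_zG-GT_z$ consists of two words with coefficients $O(L^{7\kappa})$. Since $G$ conserves the number of electrons in $X$, the one-body and pair potentials may be replaced in the commutator by
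\[
\sum_{r_i\in X}[W(r_i)-W(z_0)]+\sum_{i<j:\ r_i,r_j\in X}V(r_i-r_j)+\sum_{z\not\subset X}\ \sum_{r_i\in X,\ r_j\in z}[V(r_i-r_j)-V(z_0-r_j)].
\]
The first two sums are $O(\bar n^2)$ times an operator of kind (a). In the third, the function in brackets and all its derivatives are $O(\langle z-z_0\rangle^{-2})$ near $X\times z$, by (\ref{decay}). Multiply this function by a smooth cutoff and expand it in a Fourier series on a fixed box. This writes the term belonging to $z$ as $\sum c_{kk'}\,\rho(1_Xe_k)\rho(1_ze_{k'})$, with plane waves $e_k$ and $\sum|c_{kk'}|\le C\langle z-z_0\rangle^{-2}$. Each factor is $O(\bar n)$ times an operator of kind (a). The total coefficient is $O(\bar n^2\log L)$.

For the penalty, write $y_z=y'+\delta$ with
\[
\delta=\frac1\ell\sum_{r_i\in X}\Bigl[u\Bigl(\frac{r_i-z}\ell\Bigr)-u\Bigl(\frac{z_0-z}\ell\Bigr)\Bigr].
\]
Then $y'$ commutes with $G$, $\|\delta\|\le C\bar n/\ell^2$, and $\delta=0$ unless $|z-z_0|\le2\ell$. Hence
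\begin{equation}
[e^{i\xi y_z},G]=e^{i\xi y_z}\bigl(G-e^{-i\xi\delta}Ge^{i\xi\delta}\bigr).
\label{slow}
\end{equation}
The first factor is a word of length at most $|\xi|+1$. The second is $O(|\xi|\bar n/\ell^2)$ times an operator of kind (a). Now write $y^2\chi(y)$ as a Fourier integral, and integrate over $z$ in a disc of radius $2\ell$. The total coefficient, weighted with $|\sw|^k$, is at most $C_k\bar n$.

An operator of kind (b) commutes with $\V^\kappa$. Its commutators with the $T_z$ are given by (\ref{slow}), and only $O(\ell^2)$ of them are non-zero. The total coefficient is $O(L^{7\kappa}\bar n)=O(L^{10\kappa})$.
\end{proof}

\begin{lemma}\label{lem:LR}
Let $G$ be elementary.
\begin{enumerate}
\item[(i)] The $k$-fold commutator of $H^\kappa$ with $G$ has norm at most $C_kL^{10\kappa k}$.
\item[(ii)] Let $O$ be polynomially bounded, commute with $\Pi$, and be supported at a distance at least $L/1000$ from the location of $G$. Then $[e^{itH^\kappa}Ge^{-itH^\kappa},O]\approx0$ for $|t|\le L^\kappa$.
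\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows by induction from Lemma~\ref{lem:words} and the Leibniz rule.

For (ii), let $f(d,t)$ be the supremum of the norm of the commutator over all elementary $G$ located at a distance at least $d$ from the support of $O$. Then $f\le2\|O\|$, and $f(d,0)=0$ for $d\ge2R$. Differentiate in $t$ and apply the Leibniz rule to each word. For $t\ge0$ and $d\ge2R$ this gives
\[
f(d,t)\le CL^{10\kappa}\int_0^tf(d-2R,t')\,dt' .
\]
Negative $t$ are treated in the same way. Iterating $n=\lfloor L/(2000R)\rfloor$ times, we obtain the bound $2\|O\|(CL^{11\kappa})^n/n!$. This is negligible, because $n\ge cL^{1/10}$ and $11\kappa<1/10$.
\end{proof}

\subsection{Local generators of the parallel transport}

Fix $\kappa=1/200$. We use the quasi-adiabatic generator of refs.~\cite{HW,BMNS}, built from the bounded dynamics. Let $w$ be a real even Schwartz function with $\int w=1$ whose Fourier transform is supported in $(-\Delta/2,\Delta/2)$. Put $\mathcal W(t)=\operatorname{sgn}(t)\int_{|t|}^\infty w$. This function decays faster than any power, and $\widehat{\mathcal W}(E)=\int\mathcal W(t)e^{itE}dt$ satisfies
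\begin{equation}
\widehat{\mathcal W}(0)=0,\qquad\widehat{\mathcal W}(E)=i/E\quad\text{for }|E|\ge\Delta/2 .
\label{filter}
\end{equation}
For a cell $z$, let $H^\kappa_z[a]$ be the sum of those terms of $H^\kappa[a]$ which are supported in the disc of radius $L_0/2$ about $z$. Define
\begin{equation}
K_b[a]=\sum_z\int\mathcal W(t)\,e^{itH_z^\kappa[a]}\,(\partial_bT_z[a])\,e^{-itH_z^\kappa[a]}\,dt .
\label{K}
\end{equation}
This operator is self-adjoint and linear in $b$. It is polynomially bounded, and so are its derivatives with respect to $a$. The term $z$ is supported in the disc about $z$, depends on $a$ only in that disc, and vanishes if $b=0$ on $X_z$. Finally,
\begin{equation}
K_b[a+df]=g_fK_b[a]g_f^* .
\label{Kgauge}
\end{equation}
The last identity also holds for a multivalued $f$ such that $e^{if}$ is single-valued.

\begin{pro}\label{pro:K}
Let $H[a]$ be tame and satisfy Assumption~\ref{as:gap} with the gap $\Delta/2$. Then its ground state projection $P$ satisfies
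\begin{equation}
\partial_bP\approx i[K_b[a],P],\qquad \Tr PK_b[a]\approx0 .
\end{equation}
\end{pro}

\begin{proof}
We may absorb $a$ into $A$. Let $\psi_\mu$, $\mu\le q$, be a normalized eigenvector with the eigenvalue $E_\mu$.

We first show that $J(b)\psi_\mu$ has low energy. By Proposition~\ref{pro:regular}, $\psi_\mu$ is $\kappa'$-regular with $\kappa'=\kappa/10$. So is each vector $(H-E_\mu)^kJ(b)\psi_\mu$. By repeated use of Lemma~\ref{lem:agree}, this vector agrees, up to a negligible error, with the $k$-fold commutator of $H^{\kappa'}$ with $\partial_bH^{\kappa'}$ applied to $\Pi\psi_\mu$. Here $\Pi$ is defined with $\kappa'$. Each $\partial_bT_z$ is a polynomially bounded multiple of an elementary operator. Hence Lemma~\ref{lem:LR}(i) gives
\[
\|(H-E_\mu)^kJ(b)\psi_\mu\|\le C_kL^{C+\kappa k},
\]
with $C$ independent of $k$. It follows that $1(H-E_1>L^{2\kappa})J(b)\psi_\mu\approx0$.

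The range of $1(H-E_1\le L^{2\kappa})$ is invariant under $e^{itH}$. By Proposition~\ref{pro:regular} and Lemma~\ref{lem:agree}, $H^\kappa\approx H$ on this subspace. Duhamel's formula therefore allows us to replace $e^{itH^\kappa}$ by $e^{itH}$ on $\psi_\mu$ and on $J(b)\psi_\mu$, for $|t|\le L^\kappa$.

Times $|t|>L^\kappa$ contribute negligibly to (\ref{K}). For the other times, on the range of $\Pi$, we may replace $H_z^\kappa$ by $H^\kappa$. This follows from Duhamel's formula and Lemma~\ref{lem:LR}(ii) with $O=H^\kappa-H_z^\kappa$. Altogether,
\[
K_b\psi_\mu\approx\widehat{\mathcal W}(H-E_\mu)J(b)\psi_\mu .
\]
Both claims now follow from (\ref{filter}) and the first-order perturbation formula
\[
(\partial_bP)\psi_\mu=-(H-E_\mu)^{-1}(1-P)J(b)\psi_\mu . \qedhere
\]
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\Section{The short-range case}\label{sec:flux}

The aim of this section is the following statement.

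\begin{pro}\label{pro:index}
Let $H$ be of the form (\ref{tame}), with $V(r)=0$ for $|r|\ge R$, and let it satisfy Assumption~\ref{as:gap}. Suppose that $H_\theta$ is tame, uniformly for $|\theta|\le\theta_0$. Then $\operatorname{err}(H)\approx0$.
\end{pro}

We follow the strategy of refs.~\cite{HM,BBDF1}. The curvature is a local quantity, so it is constant along a quasi-adiabatic evolution in the fluxes. An energy estimate shows that this evolution closes up after one flux quantum.

\subsection{Threading the fluxes}

Let $b_1=\beta_1(x)dx$ and $b_2=\beta_2(y)dy$, where each $\beta_j$ is smooth, has integral one over a period, and is supported in an interval of length $L_0$. Put $a_\theta=\theta_1b_1+\theta_2b_2$. The operator $H[a_\theta]$ is gauge equivalent to $H_\theta$. For $|\theta|\le\theta_0$, let $P(\theta)$ be its ground state projection, and write $P=P(0)$.

A \emph{square} means a square of side $20L_0$ with sides parallel to the axes. Let $a$ be a closed one-form. We call a projection $P'$ of rank $q$ \emph{$a$-admissible} if the following holds. For every square $S$ and every smooth $f$ with $df=a$ on $S$, there is a unitary $Y$ supported outside $S$ such that
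\begin{equation}
P'\approx Yg_fPg_f^*Y^* .
\label{admissible}
\end{equation}
The choice of $f$ does not matter, because the total particle number is fixed. If $O$ is polynomially bounded and supported in $S$, then (\ref{admissible}) implies
\begin{equation}
\|[g_fOg_f^*,P']\|\approx\|[O,P]\|,\qquad \Tr P'g_fOg_f^*\approx\Tr PO .
\label{transfer}
\end{equation}
Fix a smooth partition of unity $\{\chi_n\}$ which consists of boundedly many functions, each supported in a disc of radius $L_0$.

\begin{lemma}\label{lem:flow}
Let $P'$ be $a$-admissible, and let $b$ be $b_1$ or $b_2$. Let $U$ solve $\dot U(t)=iK_b[a+tb]U(t)$ with $U(0)=1$. Then $U(t)P'U(t)^*$ is $(a+tb)$-admissible for $|t|\le2\pi$.
\end{lemma}

\begin{proof}
Given a square $S$, choose a translate $b'$ of $b$ whose support has a distance larger than $3L_0$ from $S$ and from the support of $b$. Then $b-b'=df$ with a single-valued $f$.

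By (\ref{gauge}), $\partial_{d(\chi_nf)}P=-i[\rho(\chi_nf),P]$. So Proposition~\ref{pro:K} shows that $K_{d(\chi_nf)}[0]+\rho(\chi_nf)$ commutes with $P$ up to a negligible error. This operator is supported in a square. Using (\ref{Kgauge}) and (\ref{transfer}), and summing over $n$, we obtain
\begin{equation}
[K_{df}[a]+\rho(f),P']\approx0 .
\label{dressed}
\end{equation}

Let $\tilde U(t)$ be the evolution generated by $K_{df}[a+t\,df]$. By (\ref{Kgauge}),
\[
\tilde U(t)=g_{tf}\exp\bigl\{it\bigl(K_{df}[a]+\rho(f)\bigr)\bigr\},
\]
and so $\tilde UP'\tilde U^*\approx g_{tf}P'g_{tf}^*$ by (\ref{dressed}). On the other hand,
\[
K_{df}[a+t\,df]=K_b[a+tb]-K_{b'}[a-tb'],
\]
and these two terms have disjoint supports. Hence $\tilde U=U'U$ with a unitary $U'$ supported outside $S$. Therefore $UP'U^*\approx U'^*g_{tf}P'g_{tf}^*U'$. Insert (\ref{admissible}) for $P'$. Since $d(tf)=tb$ on $S$, and conjugation by $g_{tf}$ preserves supports, the result has the required form.
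\end{proof}

\begin{lemma}\label{lem:energy}
(i) If $P'$ is $0$-admissible, then $P'\approx P$.

(ii) If $|\theta|\le\theta_0$ and $P(\theta)$ is $a_\theta$-admissible, then $\E(\theta)\approx\E(0)$.
\end{lemma}

\begin{proof}
Add a polynomially bounded constant so that $\V\ge0$. Let $P'$ be $a$-admissible, with $a=a_\theta$. Use the partition of unity to write $H[a]=\sum_nH^{(n)}[a]$. Here $H^{(n)}[a]$ is the Friedrichs extension of $d\Gamma((v+a)\cdot\chi_n(v+a))$ plus a polynomially bounded potential, and it is supported in a square $S_n$. The operator $H^{(n)}[a](H[a]+1)^{-1}$ is polynomially bounded.

Let $P'_n$ be the right-hand side of (\ref{admissible}) for $S_n$. The unitary $Y$ commutes with $H^{(n)}[a]$. Hence $H^{(n)}[a]P_n'$ is polynomially bounded, and $\Tr P_n'H^{(n)}[a]=\Tr PH^{(n)}[0]$.

Fix $k$, and put $\eps=L^{-k}$, $Q=(1+\eps H[a])^{-1}$ and $H_\eps=H[a]Q$. Since $QH^{(n)}[a]$ extends to a polynomially bounded operator,
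\[
H_\eps P'\approx\sum_nQH^{(n)}[a]P_n' .
\]
In particular $\|(1-Q)P'\|=\eps\|H_\eps P'\|\le C_k\eps L^C$, with $C$ independent of $k$. Multiply the displayed relation by $P'$ and take the trace. Replacing $P'Q$ by $P'$, and then $P'$ by $P_n'$, we get
\begin{equation}
\Tr P'H_\eps=\Tr PH+O(L^{C-k}).
\end{equation}
Part (ii) follows, because $\Tr P(\theta)H_\eps=\E(\theta)+O(L^{C-k})$ and $k$ is arbitrary. For (i), take $a=0$ and $k$ large. Then $H_\eps$ has a gap of at least $\Delta/2$ above the range of $P$, so that
\[
\frac\Delta2\Tr P'(1-P)\le\Tr P'H_\eps-\Tr PH_\eps=O(L^{C-k}). \qedhere
\]
\end{proof}

\subsection{Proofs of Proposition~\ref{pro:index} and Theorem~\ref{thm:short}}\label{sec:shortproof}

Write $K_j=K_j(\theta)=K_{b_j}[a_\theta]$. For $\theta\in[-2\pi,2\pi]^2$, let $U(\theta)$ be the evolution generated by $K_1$ from $(0,0)$ to $(\theta_1,0)$, followed by the one generated by $K_2$ from there to $\theta$. By Lemma~\ref{lem:flow}, $U(\theta)PU(\theta)^*$ is $a_\theta$-admissible.

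\medskip\noindent
{\it Step 1: The acceleration coefficients.} For $|\theta|\le\theta_0$, Proposition~\ref{pro:K} gives
\begin{equation}
\partial_jP(\theta)\approx i[K_j,P(\theta)],\qquad\Tr P(\theta)K_j\approx0 .
\label{parallel}
\end{equation}
Hence $P(\theta)\approx U(\theta)PU(\theta)^*$, and so $P(\theta)$ is admissible. By Lemma~\ref{lem:energy}(ii), $\E(\theta)\approx\E(0)$. Together with Lemma~\ref{lem:twist} and (\ref{interp}), this yields $\partial_i\partial_j\E(0)\approx0$.

\medskip\noindent
{\it Step 2: The curvature as a local operator.} Define
\[
\F(\theta)=\partial_1K_2-\partial_2K_1-i[K_1,K_2].
\]
Differentiate (\ref{parallel}) at $\theta=0$. The equality of the mixed derivatives of $P(\theta)$ gives $[\F(0),P]\approx0$. The second relation gives $\Tr P\partial_1K_2\approx i\Tr P[K_1,K_2]\approx-\Tr P\partial_2K_1$. Hence $\Tr P\F(0)\approx i\Tr P[K_1,K_2]$.

To compare this with $\Omega$, choose functions $f_j$ with $df_1=dx/L_x-b_1$ and $df_2=dy/L_y-b_2$. By (\ref{gauge}), $\partial_jP_\theta\approx i[K_j-\rho(f_j),P]$ at $\theta=0$. It follows that
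\[
\Omega\approx i\Tr P[K_1-\rho(f_1),K_2-\rho(f_2)].
\]
By (\ref{transfer}) and the partition of unity, $\Tr P(\theta)\rho(f_k)\approx\Tr P\rho(f_k)$. Differentiating, we get $\Tr P[\rho(f_k),K_j]\approx0$. Thus $\Omega\approx\Tr P\F(0)$.

By the support properties of the terms in (\ref{K}), $\F(\theta)$ is supported in a square $S$ around the crossing of the two strips, and it depends on $a_\theta$ only there. So $\F(\theta)=g_f\F(0)g_f^*$ with $df=a_\theta$ on $S$. Now (\ref{transfer}) shows that, for all $\theta\in[0,2\pi]^2$,
\begin{equation}
[U^*\F U,P]\approx0,\qquad\Tr PU^*\F U\approx\Omega .
\label{constant}
\end{equation}

\medskip\noindent
{\it Step 3: The holonomy.} Put $X=-i(\partial_1U)U^*-K_1$. Then $X=0$ for $\theta_2=0$, and $\partial_2X=\F+i[K_2,X]$. Consequently
\begin{equation}
(U^*XU)(\theta_1,2\pi)=\int_0^{2\pi}(U^*\F U)(\theta_1,\theta_2)\,d\theta_2 .
\label{stokes}
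\end{equation}
Let $U'(\theta_1)$ be the evolution from $(0,0)$ to $(0,2\pi)$ and then to $(\theta_1,2\pi)$. The loop $\Lambda(\theta_1)=U'(\theta_1)^*U(\theta_1,2\pi)$ satisfies $\Lambda(0)=1$ and $\partial_1\Lambda=i\Lambda\,U^*XU$. By (\ref{constant}) and (\ref{stokes}), the determinant on the range of $P$ satisfies
\begin{equation}
\det\bigl(P\Lambda(2\pi)P\bigr)\approx e^{i(2\pi)^2\Omega}.
\label{det}
\end{equation}

Let $G_j=e^{-2\pi i\rho(u_j)}$, where $u_j$ is a multivalued primitive of $b_j$. These two unitaries commute. Put $Z_1=G_1^*U(2\pi,0)$ and $Z_2=G_2^*U(0,2\pi)$. By (\ref{Kgauge}),
\[
U(2\pi,2\pi)=G_1G_2Z_2Z_1,\qquad U'(2\pi)=G_1G_2Z_1Z_2 .
\]
Hence $\Lambda(2\pi)=Z_2^*Z_1^*Z_2Z_1$. Each $Z_jPZ_j^*$ is $0$-admissible, and so $[Z_j,P]\approx0$ by Lemma~\ref{lem:energy}(i). The determinant in (\ref{det}) is therefore $\approx1$. This means that $\operatorname{dist}(2\pi\Omega,\mathbb Z)\approx0$, and Proposition~\ref{pro:index} is proved. \qed

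\begin{proof}[Proof of Theorem~\ref{thm:short}]
Let $\chi_R(r)$ be a smooth cutoff at the scale $R$, equal to $1$ for $|r|\le R/2$ and to $0$ for $|r|\ge R$. Replacing $V$ by $V\chi_R$ changes the Hamiltonian by a negligible operator. The new Hamiltonian is tame for all $\theta$ by Lemma~\ref{lem:insert}, and it still has a gap. Apply Proposition~\ref{pro:index} and the last statement of Lemma~\ref{lem:twist}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\Section{The long-range case}\label{sec:long}

Now $H$ is the Hamiltonian (\ref{ham}) under Assumptions~\ref{as:pot} and \ref{as:gap}, and $|\theta|\le\theta_0$. Let $D=V(1-\chi_R)$ be the tail of the interaction, and put $D[\mu]=\iint D(r-r')\,d\mu(r)\,d\mu(r')$.

\begin{lemma}\label{lem:tail}
If $\mu$ has total variation at most $2N$, then $|D[\mu]|\le C\|\mu\|_*^2$, up to a negligible additive term.
\end{lemma}

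\begin{proof}
By (\ref{decay}), $|\partial^\alpha D|\le C_\alpha R^{-|\alpha|}\langle r\rangle^{-1}$. Hence $|\hat D(k)|\le C_nL(1+R|k|)^{-n}$ for every $n$. Compare
\[
D[\mu]=\frac1{|\T|}\sum_k\hat D(k)|\hat\mu(k)|^2,\qquad
\|\mu\|_*^2=\frac L{|\T|}\sum_k|\hat u(\ell k)|^2|\hat\mu(k)|^2 .
\]
For $|k|\le1/\ell$ we have $|\hat u(\ell k)|\ge1/2$. The other $k$ contribute negligibly to $D[\mu]$, because $R/\ell=L^{1/40}$.
\end{proof}

\subsection{Density profiles of the ground states}

We want to replace the tail by its mean field. Different ground states may have different densities, so we first sort them by their density profiles. We write $\|\cdot\|_2$ for the Hilbert--Schmidt norm. For the vector-valued operator $\varrho$, its square is summed over the components in an orthonormal basis.

Let $f$ be a real Lipschitz function of the configuration. For the eigenvectors $\psi_\mu$ of $H_\theta$ with $\mu\le q$,
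\[
\sum_{\mu}\langle f\psi_\mu,(H_\theta-E_\mu)f\psi_\mu\rangle=\Tr P_\theta|\nabla f|^2 .
\]
On the left, the contributions from the range of $P_\theta$ cancel in pairs. This double commutator argument \cite{HvL,Koma} gives
\begin{equation}
\|(1-P_\theta)fP_\theta\|_2^2\le\frac2\Delta\Tr P_\theta|\nabla f|^2 .
\label{poincare}
\end{equation}
By (\ref{eta}), it follows that $\|(1-P_\theta)\varrho P_\theta\|_2\le C\eta$. The same bound holds for every real $1$-Lipschitz function of $\varrho$.

By Lemma~\ref{lem:centers} in Appendix~\ref{app:centers}, the range of $P_0$ has an orthonormal basis $e_1,\dots,e_q$ such that
\[
\langle e_\mu,\|\varrho-m_\mu\|_*^2\,e_\mu\rangle\le C\eta^2,
\]
where $m_\mu$ is the one-particle density of $e_\mu$. Put $\delta=\min_\mu\|\varrho-m_\mu\|_*$. Then $\Tr P_0\delta\le C\eta$. The derivative of $P_\theta$ is bounded and off-diagonal, so $|\partial_j\Tr P_\theta\delta|\le C\|(1-P_\theta)\delta P_\theta\|_2\le C\eta$. Since $\|P_\theta\delta P_\theta\|_2\le\Tr P_\theta\delta$, we conclude that
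\begin{equation}
\|\delta P_\theta\|_2\le C\eta\qquad(|\theta|\le\theta_0).
\label{concentration}
\end{equation}

Let $\eps=L^{-1/(16q^2)}$. There are fewer than $q^2$ pairs of profiles $m_\mu$. So there is a number $t\in[\eta,\eta L^{1/8}]$ such that no distance $\|m_\mu-m_{\mu'}\|_*$ lies in $(t,t/\eps^2]$. For large $L$, having a distance at most $t$ is then an equivalence relation among the profiles. Choose one profile $m_\omega$ from each class $\omega$.

Let $\xi_\omega$ be a smooth function of $\eps\|\varrho-m_\omega\|_*/t$, with values in $[0,1]$, which is $1$ for arguments below $1$ and $0$ for arguments above $2$. Choose it so that $\tilde\xi_\omega=(1-\xi_\omega^2)^{1/2}$ is also smooth. Then $|\nabla\xi_\omega|+|\nabla\tilde\xi_\omega|\le C\eps$, and the $\xi_\omega$ have disjoint supports. Where $\delta\le t/(2\eps)$, one of the $\xi_\omega$ equals $1$ and the others vanish. By (\ref{concentration}), the indicator function of the remaining configurations has norm $O(\eps)$ on the range of $P_\theta$.

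Together with (\ref{poincare}), this shows that $P_\theta\xi_\omega P_\theta$ is a projection up to $O(\eps)$. Hence there are projections $\hat P_\omega\le P_\theta$ with
\begin{equation}
\xi_\omega P_\theta=\hat P_\omega+O(\eps),\qquad \sum_\omega\hat P_\omega=P_\theta+O(\eps),\qquad \hat P_\omega\hat P_{\omega'}=O(\eps)\quad(\omega\ne\omega').
\label{sectors}
\end{equation}
Their ranks $q_\omega$ add up to $q$, and by continuity they do not depend on $\theta$. We discard the classes with $q_\omega=0$.

\subsection{Removing the tail}

Put $\lambda=\eps/t^2$, so that $L^{1/8}\le\lambda\le\eta^{-2}$ for large $L$. Define
\begin{equation}
H^\omega=H+\mathcal D_\omega,\qquad\mathcal D_\omega=\lambda\|\varrho-m_\omega\|_*^2-\tfrac12D[\varrho-m_\omega].
\end{equation}
This Hamiltonian has the form (\ref{tame}). Its pair potential is $V\chi_R$, and its one-body potential is $W+D*m_\omega$. By Lemma~\ref{lem:tail}, up to negligible terms,
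\begin{equation}
\tfrac12\lambda\|\varrho-m_\omega\|_*^2\le\mathcal D_\omega\le2\lambda\|\varrho-m_\omega\|_*^2 .
\label{penalty}
\end{equation}

\begin{lemma}\label{lem:compare}
The operator $H^\omega_\theta$ is tame, and it satisfies Assumption~\ref{as:gap} with $q_\omega$ in place of $q$ and with the gap $\Delta/4$. Its ground state projection $P^\omega_\theta$ and the energy $\E^\omega(\theta)=\Tr H^\omega_\theta P^\omega_\theta$ satisfy
\begin{equation}
\|P_\theta^\omega-\hat P_\omega\|\le C\eps^{1/2},\qquad\Bigl|\E(\theta)-\sum_\omega\E^\omega(\theta)\Bigr|\le C\eps .
\label{close}
\end{equation}
\end{lemma}

\begin{proof}
Let $E^*$ be the $q$-th eigenvalue of $H_\theta$ plus $\Delta/2$, and put $O=(E^*-H_\theta)P_\theta$. Then $H_\theta-E^*\ge-O$ and $(\Delta/2)P_\theta\le O\le CP_\theta$. Write $\xi=\xi_\omega$, $\tilde\xi=\tilde\xi_\omega$ and $\hat O=\hat P_\omega O\hat P_\omega$.

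On the support of $\tilde\xi$, (\ref{penalty}) gives $\mathcal D_\omega\ge1/(3\eps)$, which exceeds $\|O\|$. The IMS formula and (\ref{sectors}) therefore yield
\begin{equation}
H^\omega_\theta-E^*\ge-\xi O\xi-C\eps\ge-\hat O-C\eps .
\label{lower}
\end{equation}

For the opposite bound, let $\psi$ be a unit vector in the range of $\hat P_\omega$. Then $\xi\psi$ and $\xi^2\psi$ are equal to $\psi+O(\eps)$. On the support of $\xi$ we have $\|\varrho-m_\omega\|_*\le\delta+t$. So $\langle\xi\psi,\mathcal D_\omega\xi\psi\rangle\le C\lambda t^2=C\eps$, by (\ref{concentration}) and (\ref{penalty}). Hence
\begin{align}
\langle\xi\psi,(H_\theta^\omega-E^*)\xi\psi\rangle
&\le\operatorname{Re}\langle\xi^2\psi,(H_\theta-E^*)\psi\rangle+\langle\psi,|\nabla\xi|^2\psi\rangle+C\eps\notag\\
&\le-\langle\psi,\hat O\psi\rangle+C\eps .
\label{upper}
\end{align}

By the min--max principle, the lowest $q_\omega$ eigenvalues of $H_\theta^\omega-E^*$ are the non-zero eigenvalues of $-\hat O$, up to $O(\eps)$. The next eigenvalue is at least $-C\eps$. This proves the gap. It also shows that
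\[
\E^\omega(\theta)=q_\omega E^*-\Tr\hat O+O(\eps).
\]
Summing over $\omega$ with (\ref{sectors}) gives the second bound in (\ref{close}). Take the trace of (\ref{lower}) against $P_\theta^\omega$ and compare with the last equation. We obtain $\Tr(1-P_\theta^\omega)\hat O\le C\eps$. Since $\hat O\ge(\Delta/2)\hat P_\omega$, this gives the first bound in (\ref{close}).

The ground state energy of $H^\omega_\theta$ is below $E^*$. Thus (T2) follows from Lemma~\ref{lem:insert} and (\ref{penalty}). For (T1), recall that $m_\omega$ is the density of a vector in the range of $P_0$. By Proposition~\ref{pro:regular} and Lemma~\ref{lem:pauli} for $H$, it gives each cell a mass $O(L^{\kappa})$, for every $\kappa>0$. Since $|\partial^\alpha D|\le C_\alpha\langle r\rangle^{-2}$ for $\alpha\ne0$, the derivatives of $D*m_\omega$ are $O(L^{\kappa}\log L)$.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:long} and Corollary~\ref{coro}}\label{sec:longproof}

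\begin{proof}[Proof of Theorem~\ref{thm:long}]
By Lemma~\ref{lem:compare} and Proposition~\ref{pro:index}, $\operatorname{err}(H^\omega)\approx0$ for each $\omega$. Decrease $\theta_0$ so that Lemma~\ref{lem:twist} applies to $H$ and to every $H^\omega$. Then all the derivatives of $\E$, $\E^\omega$, $P_\theta$ and $P_\theta^\omega$ are bounded uniformly in $L$. By (\ref{close}) and (\ref{interp}), the second derivatives of $\E-\sum_\omega\E^\omega$ are $O(\eps^{1/2})$.

Choose an orthonormal frame for each $P^\omega_\theta$, with uniformly bounded derivatives in $\theta$. By (\ref{sectors}) and (\ref{close}), the union of these frames is within $O(\eps^{1/2})$ of an orthonormal frame $\{\psi_\mu(\theta)\}$ for $P_\theta$. The latter is obtained by applying $P_\theta$ and orthonormalizing, so it too has bounded derivatives. By (\ref{interp}), the first derivatives of the two frames differ by $O(\eps^{1/4})$. For any smooth orthonormal frame,
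\[
\Omega=i\sum_\mu\bigl(\langle\partial_1\psi_\mu,\partial_2\psi_\mu\rangle-\langle\partial_2\psi_\mu,\partial_1\psi_\mu\rangle\bigr).
\]
Hence $\Omega=\sum_\omega\Omega^\omega+O(\eps^{1/4})$, where $\Omega^\omega$ is the curvature for $H^\omega$. We conclude that
\[
\operatorname{err}(H)\le C\eps^{1/4}=CL^{-1/(64q^2)} . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro}]
For large $L$, the integer $p$ in (\ref{main}) is unique. It is constant along any continuous family of Hamiltonians which satisfies the assumptions uniformly, because $\sigma_{xy}$ is continuous along such a family.

If the gap is open for all $\phi$, the average of $2\pi\Omega$ is the Chern number of the ground state bundle \cite{NTW,AS,Koma}. It is an integer, and it is close to $p$. So it equals $p$, which proves (i).

For (ii), we may take $\tau=0$. The operators $H(\phi)$ for different $\phi$ are then unitarily equivalent by magnetic translations, so (i) applies. In this translation invariant case $2\pi\Omega=q\nu$ for every $\phi$ \cite[Section~4]{Koma}. Therefore $p=q\nu$.
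\end{proof}

\appendix
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\Section{The Coulomb potential of a layer}\label{app:coulomb}

Let $p_t(r)=|\T|^{-1}\sum_ke^{-t|k|}e^{ik\cdot r}$. This is the periodization of the Poisson kernel $(2\pi)^{-1}t\,(|r|^2+t^2)^{-3/2}$. The periodized form of $(|r|^2+d^2)^{-1/2}$ with a neutralizing background is
\[
V(r)=\frac{2\pi}{|\T|}\sum_{k\ne0}\frac{e^{-d|k|}}{|k|}e^{ik\cdot r}=2\pi\int_d^\infty\bigl(p_t(r)-|\T|^{-1}\bigr)dt .
\]
For $t\le L$, summing over the periodic images bounds the derivative $\partial^\alpha$ of the integrand by $C_\alpha[t(t+|r|)^{-3-|\alpha|}+L^{-2-|\alpha|}]$. For $t\ge L$, the Fourier series gives the bound $C_\alpha L^{-2-|\alpha|}e^{-ct/L}$. Integration over $t$ yields (\ref{decay}).

Take $\varpi=p_1$, which has the required slow variation. Since $p_t*p_1=p_{t+1}$,
\[
V-V*\varpi=2\pi\int_d^{d+1}\bigl(p_t-|\T|^{-1}\bigr)dt\ge c\,\varpi-2\pi/|\T| .
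\]
This is (\ref{repulsive}).

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\Section{Approximate joint eigenvectors}\label{app:centers}

\begin{lemma}\label{lem:centers}
Let $\varrho$ be a bounded function of the configuration with values in a real Hilbert space. Let $P$ be a projection of rank $q$ with $\|(1-P)\varrho P\|_2\le\eta$, where $\eta>0$. Then the range of $P$ has an orthonormal basis $\{e_\mu\}$ such that $\|(\varrho-m_\mu)e_\mu\|\le C_q\eta$, where $m_\mu=\langle e_\mu,\varrho e_\mu\rangle$.
\end{lemma}

\begin{proof}
We use induction on $q$; the case $q=1$ is clear. Let $\varrho_k$ be the components of $\varrho$, and put $M_k=P\varrho_kP$. For a real unit vector $n$, put $M(n)=\sum_kn_kM_k$. The $\varrho_k$ commute with each other. Hence $[M(n),M_k]$ is a difference of two products of off-diagonal blocks, and
\begin{equation}
\sum_k\|[M(n),M_k]\|_2^2\le4\eta^4 .
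\label{almost}
\end{equation}

Suppose first that, for every $n$, the spectrum of $M(n)$ on the range of $P$ has diameter at most $\eta$. The linear map which sends $n$ to the traceless part of $M(n)$ then has rank at most $q^2$ and norm at most $\sqrt q\,\eta$. Its Hilbert--Schmidt norm is thus at most $q^{3/2}\eta$, and any orthonormal basis has the required property.

Otherwise some $M(n)$ has a spectral gap of length at least $\eta/q$. This gap splits $P$ into two non-zero spectral projections $P_1$ and $P_2$. In an eigenbasis of $M(n)$, (\ref{almost}) gives $\sum_k\|P_1M_kP_2\|_2^2\le4q^2\eta^2$. Therefore $\|(1-P_i)\varrho P_i\|_2\le(1+2q)\eta$ for $i=1,2$, and the induction hypothesis applies to both projections.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{thebibliography}{99}
\bibitem{TKNN} D.~J. Thouless, M. Kohmoto, M.~P. Nightingale and M. den Nijs, Phys. Rev. Lett. {\bf 49} (1982) 405.
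\bibitem{NTW} Q. Niu, D.~J. Thouless and Y.-S. Wu, Phys. Rev. B {\bf 31} (1985) 3372.
\bibitem{AS} J.~E. Avron and R. Seiler, Phys. Rev. Lett. {\bf 54} (1985) 259.
\bibitem{NT} Q. Niu and D.~J. Thouless, Phys. Rev. B {\bf 35} (1987) 2188.
\bibitem{Koma} T. Koma, Revisiting the charge transport in quantum Hall systems, Rev. Math. Phys. {\bf 16} (2004) 1115.
\bibitem{HM} M.~B. Hastings and S. Michalakis, Quantization of Hall conductance for interacting electrons on a torus, Commun. Math. Phys. {\bf 334} (2015) 433.
\bibitem{BBDF1} S. Bachmann, A. Bols, W. De Roeck and M. Fraas, Quantization of conductance in gapped interacting systems, arXiv:1707.06491.
\bibitem{BBDF2} S. Bachmann, A. Bols, W. De Roeck and M. Fraas, A many-body index for quantum charge transport, Commun. Math. Phys. {\bf 375} (2020) 1249.
\bibitem{BBDF3} S. Bachmann, A. Bols, W. De Roeck and M. Fraas, Rational indices for quantum ground state sectors, arXiv:2001.06458.
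\bibitem{Koma2} T. Koma, Topological current in fractional Chern insulators, arXiv:1504.01243.
\bibitem{Watanabe} H. Watanabe, Insensitivity of bulk properties to the twisted boundary condition, arXiv:1803.06558.
\bibitem{GMP} A. Giuliani, V. Mastropietro and M. Porta, Universality of the Hall conductivity in interacting electron systems, arXiv:1511.04047.
\bibitem{KS} A. Kapustin and N. Sopenko, Hall conductance and the statistics of flux insertions in gapped interacting lattice systems, arXiv:2006.14151.
\bibitem{Drouot} A. Drouot, Fractional Hall conductance in quantum spin systems, arXiv:2612.10740.
\bibitem{LR} E.~H. Lieb and D.~W. Robinson, Commun. Math. Phys. {\bf 28} (1972) 251.
\bibitem{GNRS} M. Gebert, B. Nachtergaele, J. Reschke and R. Sims, Lieb--Robinson bounds and strongly continuous dynamics for a class of many-body fermion systems in $\mathbb R^d$, Ann. Henri Poincar\'e {\bf 21} (2020).
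\bibitem{HLS} B. Hinrichs, M. Lemm and O. Siebert, On Lieb--Robinson bounds for a class of continuum fermions, Ann. Henri Poincar\'e {\bf 26} (2025).
\bibitem{BdN} S. Bachmann and G. De Nittis, Lieb--Robinson bounds in the continuum via localized frames, Ann. Henri Poincar\'e {\bf 26} (2025).
\bibitem{LLS} M. Lemm, H. Lu and H.~P. Singh, Lieb--Robinson bound for one-dimensional continuum fermions, arXiv:2611.11655.
\bibitem{CGMT} H.~D. Cornean, E.~L. Giacomelli, D. Monaco and M.~H. Thorn, Universality of the Hall conductivity for a weakly interacting magnetic fermionic gas in the Hartree--Fock approximation, arXiv:2602.15522.
\bibitem{BSSW} S. Bachmann, S. Schraven, J. Shapiro and S. Warzel, Fractional Hall conductance of Laughlin states from a topological index, arXiv:2608.27767.
\bibitem{LSM} E. Lieb, T. Schultz and D. Mattis, Ann. Phys. {\bf 16} (1961) 407.
\bibitem{Kato} T. Kato, {\it Perturbation Theory for Linear Operators}, 2nd ed., Springer, 1976.
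\bibitem{Thoma} E. Thoma, Overcrowding and separation estimates for the Coulomb gas, Commun. Pure Appl. Math. {\bf 77} (2024).
\bibitem{CFKS} H.~L. Cycon, R.~G. Froese, W. Kirsch and B. Simon, {\it Schr\"odinger Operators}, Springer, 1987.
\bibitem{KuS} T. Kuwahara and K. Saito, Phys. Rev. Lett. {\bf 127} (2021) 070403.
\bibitem{YL} C. Yin and A. Lucas, Phys. Rev. X {\bf 12} (2022) 021039.
\bibitem{HW} M.~B. Hastings and X.-G. Wen, Phys. Rev. B {\bf 72} (2005) 045141.
\bibitem{BMNS} S. Bachmann, S. Michalakis, B. Nachtergaele and R. Sims, Commun. Math. Phys. {\bf 309} (2012) 835.
\bibitem{HvL} P. Horsch and W. von der Linden, Z. Phys. B {\bf 72} (1988) 181.
\end{thebibliography}

\end{document}
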